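\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\CP}{{\bbC\bbP}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dev}{dev}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{apptheorem}{Theorem}[section]
\newtheorem{applemma}[apptheorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

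\begin{document}

\title{K\"ahler metrics with small Bochner curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact K\"ahler manifold whose Bochner curvature $B$ vanishes and whose Ricci tensor equals its metric is $\CP^n$. This article determines what survives when these equations hold only approximately, and only in mean square. It is shown that if the average of $|B|^2+|\Ric-g|^2$ is below an absolute constant, then the manifold is projective, and contracting a divisor of small volume turns it into a finite quotient of a weighted projective space. If $b_2=1$, the manifold is $\CP^n$. The constant is independent of the dimension, and nothing is assumed about the volume, the diameter, the Sobolev constant, or the pointwise curvature.

The same argument shows that the Miyaoka--Yau inequality for K-semistable Fano manifolds of Picard number one has a gap, of the correct order in the dimension.

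The main tool is a vanishing theorem for tensor products of vector bundles, with constants independent of their ranks. It produces a meromorphic affine structure on the cone over the manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A pinching theorem says that a manifold whose curvature is near that of a model space resembles the model. For the round sphere of real dimension~$d$, such theorems are known when nearness is measured pointwise~\cite{Hu}, and some are known for the scale-invariant norm~$L^{d/2}$~\cite{CGY}. Below this exponent there can be none. In particular, if $d>4$, the connected sum of the sphere with a shrunken copy of \emph{any} closed manifold has curvature as close to~$1$ as one likes in~$L^2$.

The curvature of a K\"ahler metric consists of the scalar curvature, the traceless Ricci tensor, and the Bochner tensor~$B$. Bochner~\cite{Bo} used $B$ to prove a pinching theorem: he restricted the Betti numbers of compact K\"ahler manifolds on which $B$ is everywhere small in comparison with the Ricci tensor. The case $B=0$ is now well understood. The compact examples are locally symmetric, by work of Kamishima~\cite{Ka} and Bryant~\cite{Br}, and Bryant found such a metric on every weighted projective space. Iwai~\cite{Iw} has treated singular spaces of constant scalar curvature. When $B$ is merely small, there are isolation theorems for K\"ahler--Einstein metrics~\cite{IK,CDLR,BK}. In complex dimension~$n$, they use the scale-invariant $L^n$ norm of~$B$ together with a Sobolev or Yamabe constant.

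However, the norm of~$B$ that Chern classes detect is the $L^2$ norm. It is the source of the Miyaoka--Yau inequality for K\"ahler--Einstein metrics~\cite{CO}, in which equality with $c_1>0$ characterizes~$\CP^n$ and, among singular varieties, its finite quotients~\cite{GKP,DGP}. For K-unstable versions, see~\cite{HI}. It is therefore natural to ask what a small $L^2$ norm implies. For a compact connected K\"ahler manifold $(M,g)$ of complex dimension $n\ge2$, set
\[
\eps(g)^2=\fint_M\bigl(|B|^2+|\Ric-g|^2\bigr),
\]
where $\fint$ denotes the average. For $n\ge3$, a small blow-up of a point hardly changes $\eps$, so the complex structure cannot be determined by it. The result of this article is that, in contrast with the Riemannian case, birational modification is the only freedom that remains.

Theorem~\ref{thm: pinching} asserts that if $\eps(g)<1/40$, then $M$ is projective and unirational, and that $M$ is biholomorphic to $\CP^n$ if also $b_2(M)=1$. Moreover, if $\eps(g)$ is below a smaller absolute constant, then $M$ has a birational contraction
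\[
M\dashrightarrow \CP^{[w]}/G
\]
to a finite quotient of a weighted projective space, and this contraction is an open embedding away from its exceptional divisor. The volume of that divisor, relative to the volume of~$M$, is $O(\eps^2)$, and the ratios of the weights are $1+O(\eps)$. All the constants are independent of~$n$. Thus Bryant's orbifolds, which have no smooth completions with $B=0$, appear as the models for smooth manifolds on which $B$ is small.

The examples in \S\ref{ssec: examples} show that the threshold has the right order and that the divisor and the group are both needed, even for K\"ahler--Einstein metrics.

Theorem~\ref{thm: gap} is the algebraic counterpart. It shows that a K-semistable Fano manifold of Picard number one, other than $\CP^n$, satisfies
\[
\bigl(2(n{+}1)\,c_2-n\,c_1^2\bigr)\,c_1^{n-2}>\frac{c_1^n}{48\,(n{+}1)}\,.
\]
For the quadric, the left side is $(n{+}2)\,c_1^n/n^2$. Boundedness of Fano manifolds gives some gap in each dimension, but I know of no earlier estimate of this order. (A sharp gap is known for the volume~\cite{LMZ}.) Without the hypothesis on the Picard number, the inequality is false.

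Since $L^2$ is supercritical for $n\ge3$, the proofs cannot proceed by bounding the curvature pointwise. They begin instead with the tangent bundle of the cone over~$M$, which descends to Tian's extension~$E$ of $TM$ by the trivial bundle~\cite{Ti}. As in the work of Kobayashi and Ochiai~\cite{KO}, the aim is to find a holomorphic connection. The obstruction is an Atiyah class~\cite{At} in $H^1(E^*\otimes E^*\otimes E)$. Theorem~\ref{thm: vanishing} shows that any such class dies when poles are allowed along a small divisor. The idea of deducing vanishing from Bogomolov's inequality is due to Mumford and Reider (see \cite{Re,La1}, and \cite{Su} for higher rank). Applied directly to a tensor product, it loses a power of the rank. I avoid this loss by letting the tensor product act on exterior algebras. The one nonlinear equation required, a scalar vortex equation on a curve, is solved in the Appendix.

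Theorem~\ref{thm: affine} then shows that the resulting connection is flat and that the projective coordinates of~$M$ are polynomials in its affine coordinates. This gives the uniformization.

\section{Curvature and Slopes}

First, some conventions. Put $N=n+1$ and $\Omega=i\,g_{j\bar k}\,dz^j\wedge d\bar z^k$. The curvature $\Theta=\sum\Theta_{j\bar k}\,dz^j\wedge d\bar z^k$ of a Hermitian holomorphic bundle is normalized so that $\frac i{2\pi}\Tr\Theta$ represents~$c_1$. In a unitary frame, $\Lambda\Theta=\sum\Theta_{j\bar\jmath}$, and the squared norm of a tensor is the sum of the squared moduli of its components. The curvature of $TM$ is~$R$, and $\Ric=\Lambda R$. Except in the Appendix, $C$ denotes an absolute constant.

\subsection{The curvature defect}
Define
\[
Q_{i\bar\jmath k\bar l}=R_{i\bar\jmath k\bar l}-\tfrac1N\bigl(g_{i\bar\jmath}\,g_{k\bar l}+g_{i\bar l}\,g_{k\bar\jmath}\bigr),
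\qquad q=\Lambda Q=\Ric-g .
\]
If $q_0$ is the traceless part of~$q$, the orthogonal decomposition of $Q$ gives
\begin{equation}\label{eq: Q}
|Q|^2=|B|^2+\tfrac4{n+2}\,|q_0|^2+\tfrac2{n(n+1)}\,(\Tr q)^2\ \le\ |B|^2+|q|^2 .
\end{equation}

\subsection{Degrees}
Given a K\"ahler class $h$, define the \emph{degree} of $\gamma\in H^{2p}(M)$ to be $\gamma\, h^{n-p}/h^n$. When a metric is given, I take
\[
h=[\Omega]/(2\pi N).
\]
A hyperplane in $\CP^n$ with $\Ric=g$ then has degree~$1$, and a divisor~$D$ has degree $2\pi\frac Nn\operatorname{vol}(D)/\operatorname{vol}(M)$.

For a bundle $F$ of rank~$r$, let $\mu(F)=\deg c_1(F)/r$, and let $\mu_1(F)\ge\dots\ge\mu_r(F)$ be the slopes of its Harder--Narasimhan filtration, repeated according to rank. For an integer~$a$, set
\[
\sigma(F,a)^2=\sum_j\bigl(\mu_j(F)-a\bigr)^2,
\qquad
\delta(F,a)=-2\deg\bigl[\ch(F)\,e^{-ah}\bigr]_2\,,
\]
where $[\;]_2$ is the component in~$H^4$. Both are unchanged when $(F,a)$ is replaced by $(F^*,-a)$.

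When $h$ is rational, I use the following facts from \cite[\S\S3.1, 3.2, 7.2, 7.3]{HL}.
\begin{enumerate}
\item $\mu_1(F\otimes F')=\mu_1(F)+\mu_1(F')$.
\item The $\mu_j$ are unchanged when $F$ and $h$ are pulled back to a finite cover.
\item (Mehta--Ramanathan) Given finitely many bundles, there is a smooth complete intersection curve on which all of them have the same~$\mu_j$ as on~$M$. Here degrees on the curve are normalized so that $\deg h=1$.
\item (Bogomolov) A semistable torsion-free sheaf of rank $r$ satisfies the inequality $\deg(2\ch_2-c_1^2/r)\le0$.
\end{enumerate}

\subsubsection{Two inequalities}
The \emph{mean curvature} $K$ of a Hermitian bundle $F$ is $\Lambda\Theta$ times the positive constant, depending only on the base, that makes $\deg c_1(F)=\fint\Tr K$. On $M$, this constant is $N/n$. A saturated subsheaf $F'$, with orthogonal projection~$\Pi$, satisfies \cite[Chapter~V]{Ko}
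\begin{equation}\label{eq: CW}
\deg c_1(F')\le\fint\Tr(\Pi K).
\end{equation}
The first lemma is an $L^1$ form of the Atiyah--Bott lower bound~\cite{AB}.

\begin{lemma}\label{lem: AB}
If $f$ is a smooth real function with average $\bar f$, then
\[
\Bigl(\sum_j\bigl(\mu_j(F)-\bar f\bigr)^2\Bigr)^{1/2}\le\fint|K-fI| .
\]
\end{lemma}

\begin{proof}
Split the Harder--Narasimhan filtration orthogonally, away from a subvariety, and let $\Psi$ act on the piece of slope $\mu_j$ by $\mu_j-\bar f$. Then $\Psi$ is a multiple of~$I$ plus a positive combination of the projections onto the terms of the filtration. By~\eqref{eq: CW}, $\sum(\mu_j-\bar f)\mu_j\le\fint\Tr(\Psi K)$. The eigenvalues of $\Psi$ are constant, so subtracting $\fint f\Tr\Psi$ gives
$|\Psi|^2\le\fint\Tr\bigl(\Psi(K-fI)\bigr)\le|\Psi|\fint|K-fI|$.
\end{proof}

\begin{lemma}\label{lem: Bog}
If $h$ is rational and $F$ has rank~$r$, then
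\[
\deg\bigl(2\ch_2(F)-c_1(F)^2/r\bigr)\le\sum_j\bigl(\mu_j(F)-\mu(F)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Let the graded pieces have ranks $r_\nu$ and first Chern classes $r_\nu\gamma_\nu$, and put $\gamma=c_1(F)/r$. By Bogomolov's inequality, the left side is at most $\sum r_\nu\deg(\gamma_\nu-\gamma)^2$. By the Hodge index theorem, $\deg(\eta^2)\le(\deg\eta)^2$ for every real $(1,1)$-class~$\eta$.
\end{proof}

\subsection{The cone}\label{ssec: cone}
Suppose that $h$ is rational, and choose a very ample line bundle $A$ with $c_1(A)=mh$. Let $\pi:Y\to M$ be the complement of the zero section in~$A^*$, and let $\xi$ be $m$ times the generator of the $\bbC^*$-action. Sections of $A$ are functions on~$Y$ that satisfy $\xi f=mf$. The invariant holomorphic vector fields on $Y$ are the sections of a bundle~$E$ of rank~$N$ on~$M$, and
\[
0\longrightarrow\cO\,\xi\longrightarrow E\longrightarrow TM\longrightarrow0
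\]
is exact, with extension class a nonzero multiple of~$h$.

Given the metric $g$, choose a Hermitian norm on $A^*$ whose $m$-th root $\rho$ satisfies $Ni\,\partial\db\log\rho^2=\pi^*\Omega$. Then $Ni\,\partial\db\rho^2$ is the K\"ahler form of a metric $\hat g$ on~$Y$, whose connection $\hat\nabla$ is $\bbC^*$-invariant. The invariant metric $\rho^{-2}\hat g$ is a Hermitian metric on~$E$, and it identifies $\xi^\perp$ isometrically with~$TM$. In normal coordinates $z$ on $M$ and a suitable fiber coordinate~$t$,
\[
N\rho^2=N|t|^2+|tz|^2-\tfrac14|t|^2\,Q(z,\bar z,z,\bar z)+O(|z|^5).
\]
Hence the curvature of $\hat\nabla$ is $Q$, extended by zero in the direction of~$\xi$. The curvature of $E$ is therefore
\begin{equation}\label{eq: curv E}
\Theta_{j\bar k}=\tfrac1N\,g_{j\bar k}\,I+Q_{j\bar k}\,,\qquad\text{so that}\qquad K=I+\tfrac Nn\,q .
\end{equation}

\begin{proposition}\label{prop: E}
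With $\eps=\eps(g)$, one has $\sigma(E,1)\le\frac32\eps$ and
\begin{equation}\label{eq: delta}
\delta(E,1)=\frac{N^2}{n(n{-}1)}\fint\bigl(|Q|^2-|q|^2\bigr)\le\frac{N^2}{n(n{-}1)}\fint|B|^2\le\tfrac92\,\eps^2 .
\end{equation}
\end{proposition}

\begin{proof}
The first claim is Lemma~\ref{lem: AB} with $f=1$. By~\eqref{eq: curv E}, the class $2[\ch(E)e^{-h}]_2$ is represented by $\Tr(\frac i{2\pi}Q)^2$. The second claim then follows from~\eqref{eq: Q} and the identity
$n(n{-}1)\Tr(iQ)^2\wedge\Omega^{n-2}=(|q|^2-|Q|^2)\,\Omega^n$.
\end{proof}

\section{A Vanishing Theorem for Tensor Products}

In this section, $M$ is any projective manifold of dimension at least~$2$ and $h$ is a rational ample class.

\subsection{Exterior algebras}
Let $F_1,\dots,F_k$ be Hermitian vector spaces and let $\cF=\Lambda^\bullet F_1\otimes\dots\otimes\Lambda^\bullet F_k$. This is the ordinary tensor product, taken without signs. Exterior multiplication in each factor defines a linear map
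\[
c:F_1\otimes\dots\otimes F_k\longrightarrow\Hom(\cF,\cF).
\]
Write $\tr$ for the trace divided by the dimension, and put $\|X\|^2=\tr X^*X$. What matters in the next lemma is that the dimensions of the $F_i$ do not appear.

\begin{lemma}\label{lem: moments}
If $b=c(w)$, then $\tr b^*b=2^{-k}|w|^2$ and $\tr(b^*b)^2\le2^{-k}|w|^4$. If $K_i$ is a Hermitian endomorphism of~$F_i$ for each $i$, and $K'$ is the traceless part of the induced derivation of~$\cF$, then $\|K'\|^2=\frac14\sum|K_i|^2$.
\end{lemma}

\begin{proof}
On a single exterior algebra, let $e_i$ denote multiplication by the $i$-th vector of an orthonormal basis. Then
\[
\tr(e_i^*e_j)=\tfrac12\delta_{ij}\,,\qquad
\tr(e_i^*e_je_l^*e_p)=\tfrac14(\delta_{ij}\delta_{lp}+\delta_{ip}\delta_{jl}).
\]
The first formula gives $\tr b^*b$. The second gives $\tr(b^*b)^2=4^{-k}\sum_S\Tr(w_S^*w_S)^2$. Here $S$ runs over the subsets of $\{1,\dots,k\}$, and $w_S$ is $w$ regarded as a matrix whose rows are indexed by the factors in~$S$ and whose columns are indexed by the others. Each of these $2^k$ traces is at most $|w|^4$.

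Finally, if the $\lambda_\nu$ are the eigenvalues of all the $K_i$, then the eigenvalues of $K'$ are the sums $\frac12\sum\pm\lambda_\nu$, with every choice of signs occurring once.
\end{proof}

\subsection{Splitting with small poles}

\begin{theorem}\label{thm: vanishing}
Let $E_1,\dots,E_k$ be vector bundles on~$M$, and let $a_1,\dots,a_k$ be integers with sum~$-1$. Put
\[
\delta=\sum\delta(E_i,a_i),\qquad \sigma^2=\sum\sigma(E_i,a_i)^2,\qquad\theta=\sqrt{1-2^{-k}}\,.
\]
Suppose that $0<\tau<\frac12(1-\sqrt k\,\sigma)$ and
\begin{equation}\label{eq: hyp}
\Bigl(\sqrt{(1-\tau)^2+\sigma^2}+\theta\tau\Bigr)^2<1-\delta .
\end{equation}
Let $W=E_1\otimes\dots\otimes E_k$. Then, for every extension
\[
0\longrightarrow W\longrightarrow\hat W\longrightarrow\cO\longrightarrow0,
\]
there is an effective divisor $D$, possibly zero, with $\deg D\le\tau$, such that the inclusion $\cO(-D)\to\cO$ lifts to~$\hat W$.
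\end{theorem}

\begin{proof}
The proof has three parts: a reduction to a statement about slopes, a lower bound for the instability of an auxiliary bundle, and an upper bound for the same quantity.

\emph{Reduction.} It suffices to show that $\mu_1(\hat W)\ge-\tau$. Indeed, suppose that this holds, and let $S\subset\hat W$ be the maximal destabilizing subsheaf, of rank~$r$. Since $\mu_1(W)\le-1+\sqrt k\,\sigma<-2\tau$, the map $S\to\cO$ is nonzero. Its image has nonpositive degree and its kernel lies in~$W$. If $r\ge2$, this gives $-r\tau\le\deg c_1(S)<-2(r{-}1)\tau$, which is impossible. Thus $S$ is reflexive of rank one and embeds in~$\cO$, so $S=\cO(-D)$ with $\deg D\le\tau$.

Assume, then, that $\mu_1(\hat W)<-\tau$. After passing to a smooth finite cover \cite[Theorem~4.1.10]{La2}, which changes none of the numbers involved, one has $h=c_1(L)$ for an ample line bundle~$L$. Put $F_i=E_i\otimes L^{-a_i}$, so that $W=F_1\otimes\dots\otimes F_k\otimes L^{-1}$.

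\emph{The lower bound.} Form the bundle $\cF=\bigotimes\Lambda^\bullet F_i$. The map $c$ sends $W$ to $\Hom(\cF,\cF\otimes L^{-1})$, so the class $\alpha\in H^1(W)$ of~$\hat W$ defines an extension
\[
0\longrightarrow\cF\otimes L^{-1}\longrightarrow\cG\longrightarrow\cF\longrightarrow0 .
\]
If the $x_\nu$ are the Chern roots of all the $F_i$, then
\[
\ch(\cG)=(1+e^{-h})\prod(1+e^{x_\nu})
=\rk\cG\cdot e^{c_1(\cG)/\rk\cG}\,\cosh\frac h2\,\prod\cosh\frac{x_\nu}2\,.
\]
Since $\deg\sum x_\nu^2=-\delta$, Lemma~\ref{lem: Bog} yields
\begin{equation}\label{eq: lower}
\tfrac14(1-\delta)\le s^2,\qquad\text{where}\quad s^2=\frac1{\rk\cG}\sum_j\bigl(\mu_j(\cG)-\mu(\cG)\bigr)^2 .
\end{equation}

\emph{The upper bound.} Restrict to a curve $\Sigma$ on which the $F_i$, $\hat W$, and $\cG$ have the same slopes as on~$M$. Let $\ell$ be the ordinary degree of $L$ on~$\Sigma$. Give $L$ a metric with Chern form $\ell\,\Upsilon$, where $\Upsilon$ is an area form of total mass~$1$. The mean curvature of a bundle on $\Sigma$ is then given by $\frac i{2\pi}\Theta=\ell K\Upsilon$.

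Fix $\eta>0$. By the Narasimhan--Seshadri theorem, in the form given in \cite[\S8]{AB}, the $F_i$ have metrics whose mean curvatures satisfy $\sum\fint|K_i|^2\le\sigma^2+\eta$. These induce metrics on $W$ and~$\cF$.

Since $\mu_1(\hat W)<-\tau$, Theorem~\ref{thm: vortex} of the Appendix applies with $t=\ell\tau$. It gives a smooth function $\phi$ with the following properties. After the metric of $L^{-1}$ is multiplied by $e^\phi$, its mean curvature is $-1+\tau-u$, where $u\ge0$ and $\fint u=\tau$. Moreover, $u$ is a constant multiple of the squared norm of the harmonic representative $\beta$ of $\alpha|_\Sigma$ for the new metric.

For any $\lambda>0$, the bundle $\cG|_\Sigma$ is isomorphic to the orthogonal sum $(\cF\otimes L^{-1})\oplus\cF$ with $\db$-operator modified by $\lambda\,c(\beta)$. Because $c$ is parallel, $c(\beta)$ is harmonic, so the off-diagonal blocks of the curvature vanish. By the Gauss--Codazzi equations, the mean curvature of $\cG$ is
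\[
K=\begin{pmatrix}K_\cF-1+\tau-u+bb^*&0\\0&K_\cF-b^*b\end{pmatrix},
\]
where $K_\cF$ is the mean curvature of~$\cF$ and, in unitary frames at each point, $b=c(w)$ with $w$ a constant multiple of $\lambda\beta$. Choose $\lambda$ so that $|w|^2=u/2$. If $K'$ is the traceless part of $K_\cF$, then the traceless part of $K$ is $X_0+X_1$, where
\[
X_0=\begin{pmatrix}K'-\frac{1-\tau}2&0\\0&K'+\frac{1-\tau}2\end{pmatrix},
\qquad
X_1=\begin{pmatrix}bb^*-\frac u2&0\\0&\frac u2-b^*b\end{pmatrix}.
\]
By Lemma~\ref{lem: moments},
\begin{align*}
\|X_0\|^2&=\tfrac14\Bigl((1-\tau)^2+\sum|K_i|^2\Bigr),\\
\|X_1\|^2&\le\tfrac14u^2-2^{-k}u\,|w|^2+2^{-k}|w|^4=\tfrac14\theta^2u^2 .
\end{align*}
Apply Lemma~\ref{lem: AB} with $f=\tr K$. It gives
\[
2s\le2\fint\|X_0\|+2\fint\|X_1\|\le\sqrt{(1-\tau)^2+\sigma^2+\eta}+\theta\tau .
\]
Letting $\eta\to0$ and using~\eqref{eq: lower} contradicts~\eqref{eq: hyp}.
\end{proof}

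\begin{remark}[Concentration]
Only the average of $u$ enters the last estimate. It therefore does no harm if the class~$\alpha$ concentrates, and this is why no pointwise control of the curvature is ever needed.
\end{remark}

\section{Affine Structures and Uniformization}

\subsection{Invariant connections}\label{ssec: connections}
Return to the cone $Y$ of \S\ref{ssec: cone}. Over small open sets in~$M$, the tangent bundle of $Y$ has $\bbC^*$-invariant holomorphic connections, and any two of them differ by a section of
\[
W=E^*\otimes E^*\otimes E .
\]
They are therefore the local splittings of an extension $\hat W$ of $\cO$ by~$W$. A lift of $\cO(-D)\to\cO$ to $\hat W$ is an invariant connection $\nabla$ on $Y^\circ=\pi^{-1}(M\setminus D)$ whose Christoffel symbols, in invariant frames, have poles bounded by~$D$. I will call this a \emph{connection with poles on~$D$}. Theorem~\ref{thm: vanishing} applies to $\hat W$ with
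\begin{equation}\label{eq: data}
k=3,\qquad \delta=3\,\delta(E,1),\qquad\sigma^2=3\,\sigma(E,1)^2,\qquad\theta=\sqrt{7/8}<\tfrac{15}{16}\,.
\end{equation}

\subsection{The developing map}

\begin{theorem}\label{thm: affine}
Suppose that $\nabla$ is a connection with poles on~$D$ and that
\[
3\,\sigma(E,1)+\deg D<1 .
\]
Then there are a finite group $G\subset\GL(N,\bbC)$, a Zariski open set $U\subset\bbC^N$ on which $G$ acts freely, and an algebraic isomorphism $U/G\simeq Y^\circ$, with the following properties:
\begin{enumerate}
\item $\nabla$ corresponds to the standard flat connection;
\item $\xi$ corresponds to a $G$-invariant field $\sum_{i=0}^n c_i\,x_i\,\partial/\partial x_i$ with rational~$c_i$;
\item $\bbC^N\setminus U$ has codimension at least~$2$.
\end{enumerate}
In particular, $M$ is unirational. If $b_2(M)=1$, then $D=0$ and $M\simeq\CP^n$.
\end{theorem}

\begin{proof}
Write $\sigma_1=\sigma(E,1)$ and $d=\deg D$. Then
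\begin{equation}\label{eq: slopes}
\mu_1\bigl(E^{\otimes a}\otimes(E^*)^{\otimes b}(jD)\bigr)\le a-b+(a+b)\,\sigma_1+jd ,
\end{equation}
and a bundle with $\mu_1<0$ has no nonzero sections. The torsion of $\nabla$ is a section of such a bundle with $(a,b,j)=(1,2,1)$, and the curvature is one with $(a,b,j)=(1,3,2)$. Hence both vanish.

Let $f_1,\dots,f_l$ be a basis of $H^0(M,A)$. These functions embed $Y$ in~$\bbC^l$. Each covariant differentiation increases the poles by at most~$D$, so $\nabla^jf_\nu$ is a section of $A\otimes(E^*)^{\otimes j}(jD)$. This bundle has $\mu_1\le m-j(1-\sigma_1-d)$, which is negative for large~$j$. Thus each $f_\nu$ is a \emph{polynomial} in the affine coordinates of~$\nabla$.

Let $G$ be the holonomy group of the affine structure, a group of affine maps of $\bbC^N$. Let $p:\tilde Y\to Y^\circ$ be the corresponding Galois cover, with developing map $\dev:\tilde Y\to\bbC^N$. By the preceding paragraph, there is a polynomial map $P:\bbC^N\to\bbC^l$ with
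\[
P\circ\dev=p,\qquad P\circ\gamma=P\quad\text{for all $\gamma\in G$}.
\]
Since $P$ is an immersion along $U=\dev(\tilde Y)$, the field $\bbC(x_0,\dots,x_n)$ is a finite extension of the field generated by the components of~$P$. The group $G$ acts faithfully by automorphisms of this extension, so it is finite.

Suppose that $\dev(y)=\dev(y')$. Then $p(y)=p(y')$, so $y'=\gamma y$ for some $\gamma\in G$, and $\gamma$ fixes $\dev(y)$. Since $P$ is injective near that point, $\gamma=1$. Hence $\dev$ identifies $\tilde Y$ with~$U$. The map $P:U\to Y^\circ$ is proper, so $U$ is closed, as well as open, in $P^{-1}(Y^\circ)$. The latter set is Zariski open in~$\bbC^N$, because $P$ maps into the closure of~$Y^\circ$. It is therefore connected, and it equals~$U$. Thus $P$ induces a bijective morphism $U/G\to Y^\circ$ of smooth varieties, which is an isomorphism.

The field $\xi$ preserves $\nabla$, so it lifts to a $G$-invariant affine vector field on~$\bbC^N$. Its flow at time $2\pi i/m$ is the identity on $Y$ and so lies in~$G$. Hence $G$ and the flow in imaginary time generate a compact group, in which the flow is central. Take a fixed point of this group as the origin and diagonalize the flow. This gives~(2).

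If $\bbC^N\setminus U$ contained a hypersurface, the union of its components of codimension one would be invariant under $G$ and~$\xi$. A power of its equation would descend to a nonconstant, nowhere vanishing, homogeneous regular function $y$ on~$Y^\circ$. Then $dy/y$ would be a nonzero section of $E^*(D)$, contrary to~\eqref{eq: slopes}. This gives~(3).

Finally, suppose that $b_2(M)=1$. Since $M$ is unirational, $b_1(M)=0$. If $D\ne0$, a multiple of $D$ is then the divisor of a section of a power of~$A$. This section is a nonconstant unit on $Y^\circ$, which (3) forbids. So $D=0$.

If some $c_i\le0$, the elementary symmetric functions of the $G$-translates of $x_i$ are sections of nonpositive powers of~$A$, hence constants, which is absurd. So all the $c_i$ are positive. Since $M$ is compact, $U=\bbC^N\setminus\{0\}$. The group $H\subset\GL(N,\bbC)$ generated by $G$ and the flow of~$\xi$ acts freely on~$U$, because $G$ acts freely on $U$ and $\bbC^*$ acts freely on~$Y$. Each element of $H$ has a common eigenvector with the flow, so its product with some element of the flow has a fixed point in~$U$. Hence $H$ is the flow itself. Freeness then forces the $c_i$ to be equal, and $M=U/H=\CP^n$.
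\end{proof}

\subsection{The weights}
When $D\neq0$, the argument just given does not show that the $c_i$ are positive. For this, I compare $\nabla$ with the connection of the metric.

\begin{proposition}\label{prop: weights}
In Theorem~\ref{thm: affine}, suppose that $h=[\Omega]/(2\pi N)$ for a metric $g$ with $\eps=\eps(g)$, and that $\deg D\le400\,\eps^2$. If $\eps$ is below an absolute constant, then $|c_i-1|\le C\eps$ for all~$i$.
\end{proposition}

\begin{proof}
The difference $\Gamma=\hat\nabla-\nabla$ is a smooth section of $W$ over $M\setminus D$. Since $\nabla$ is holomorphic, $|\db\Gamma|=|Q|$. Write $\partial$ for the $(1,0)$-part of a Chern connection, and put $v=1+|\Gamma|^2$. The first step is to prove that
\begin{equation}\label{eq: Gamma}
\fint\frac{|\Gamma|^2}{v}+\fint\frac{|\partial\Gamma|^2}{v^2}\le C\eps^2 .
\end{equation}

A nowhere vanishing smooth section $\psi$ of a Hermitian holomorphic bundle on $M$ spans a line bundle of degree zero. The Gauss--Codazzi equation for this line bundle gives
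\begin{equation}\label{eq: trivial}
\fint\frac{|(\partial\psi)^\perp|^2}{|\psi|^2}
=\fint\frac{\langle\Lambda\Theta\,\psi,\psi\rangle+|(\db\psi)^\perp|^2}{|\psi|^2}\,,
\end{equation}
where $\perp$ denotes the component orthogonal to~$\psi$. Give $\cO(D)$ a metric of constant mean curvature, and let $s_D$ be its canonical section. For a constant $t>0$, apply~\eqref{eq: trivial} to
\[
\psi=(t,\ s_D,\ s_D\Gamma)\quad\text{in}\quad\cO\oplus\cO(D)\oplus W(D),
\]
which is smooth across~$D$. One has $|\db\psi|^2\le|Q|^2|\psi|^2$. By~\eqref{eq: curv E}, $\Lambda\Theta\le-\frac nN+3|q|$ on~$W$. As $t\to0$, the integrand on the left converges on $M\setminus D$ to a function that is at least $|\partial\Gamma|^2/v^2$. Fatou's lemma and dominated convergence give
\[
\fint\frac{|\partial\Gamma|^2}{v^2}+\frac nN\fint\frac{|\Gamma|^2}v
\le\deg D+3\fint|q|\,\frac{|\Gamma|^2}v+\fint|Q|^2 .
\]
The middle term on the right is at most $3\eps\bigl(\fint|\Gamma|^2/v\bigr)^{1/2}$, and $n/N\ge2/3$. This proves~\eqref{eq: Gamma}.

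Now let $c$ be one of the $c_i$, occurring $p$ times. Let $\Pi$ be the orthogonal projection onto the span of the fields $\partial/\partial x_i$ with $c_i=c$, and let $Z$ be the Gram determinant of these fields with respect to~$\hat g$. The function
\[
\varphi=\tfrac1p\log Z-(1-c)\log\rho^2
\]
is invariant under $G$ and~$\xi$, so it is defined on $M\setminus D$. The fields $\partial/\partial x_i$ are $\nabla$-parallel. Hence, for a unitary frame $e_1,\dots,e_n$ of $\xi^\perp$, with $\Delta\varphi=\sum\varphi_{j\bar\jmath}$,
\begin{align*}
e_j(\varphi)&=\tfrac1p\Tr\bigl(\Pi\,\Gamma(e_j)\bigr),\\
\Delta\varphi&=-\tfrac1p\Tr(\Pi q)+\tfrac1p\sum_j\bigl|(I-\Pi)\,\Gamma(e_j)\,\Pi\bigr|^2-\tfrac nN(1-c).
\end{align*}
The second formula is the Gauss--Codazzi equation for the span. It follows that
\begin{equation}\label{eq: phi}
|\partial\varphi|\le|\Gamma|,\qquad\bigl|\Delta\varphi+\tfrac nN(1-c)\bigr|\le|q|+|\Gamma|^2 .
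\end{equation}

Let $\chi$ be a fixed smooth function of $|\Gamma|^2$, with values in $[0,1]$, that equals $1$ where $|\Gamma|^2\le1$ and $0$ where $|\Gamma|^2\ge2$. By~\eqref{eq: Gamma}, the set $\{|\Gamma|\ge1\}$ has relative volume at most $C\eps^2$. On the support of $d\chi$, one has $|d\chi|\le C(|\partial\Gamma|+|Q|)$. Therefore
\[
\fint\chi\ge1-C\eps^2,\qquad\fint\chi\,|\Gamma|^2\le C\eps^2,\qquad\fint|d\chi|\,|\partial\varphi|\le C\eps^2 .
\]
The form $\chi\,\partial\varphi$ is bounded and has integrable divergence. Since $D$ has real codimension two, there are cutoff functions that vanish near $D$, tend to~$1$, and have differentials tending to $0$ in~$L^1$. So one may integrate by parts, obtaining $|\fint\chi\,\Delta\varphi|\le C\eps^2$. Multiplying the second inequality of~\eqref{eq: phi} by $\chi$ and averaging now gives
$\frac23(1-C\eps^2)\,|1-c|\le\eps+C\eps^2$.
\end{proof}

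\subsection{The pinching theorem}
For positive integers $w_0,\dots,w_n$, let $\CP^{[w]}$ denote the weighted projective space with these weights.

\begin{theorem}\label{thm: pinching}
Let $(M,g)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and let $\eps=\eps(g)$.
\begin{enumerate}
\item If $\eps<1/40$, then $M$ is projective and unirational. If, in addition, $b_2(M)=1$, then $M$ is biholomorphic to~$\CP^n$.
\item There are absolute constants $\eps_0>0$ and $C$ with the following property. If $\eps\le\eps_0$, then there exist a reduced divisor $D\subset M$, possibly empty, weights $w_0,\dots,w_n$, and a finite group $G$ acting linearly on~$\CP^{[w]}$, such that
\[
\deg D\le C\eps^2,\qquad \max w_i\le(1+C\eps)\min w_i\,,
\]
and $M\setminus D$ is isomorphic to the complement in $\CP^{[w]}/G$ of a closed algebraic subset of codimension at least~$2$. The divisor $D$ has $b_2(M)-1$ components.
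\end{enumerate}
\end{theorem}

\begin{proof}
If $\eps=0$, then $g$ has constant positive holomorphic sectional curvature and $M=\CP^n$. So assume that $0<\eps<1/40$.

By~\eqref{eq: CW}, a rank one subsheaf of $\Lambda^2T^*M$ has degree at most $\frac Nn\fint(-2+2|q|)$, which is negative. Thus $h^{2,0}(M)=0$, so $M$ is projective and the rational classes are dense in its K\"ahler cone. A sufficiently small perturbation of $g$ keeps $\eps<1/40$ and changes $\eps$ and the degrees of all effective divisors by a factor of at most~$2$. One may therefore assume that $h$ is rational.

By Proposition~\ref{prop: E}, the numbers in~\eqref{eq: data} satisfy $\delta\le\frac{27}2\eps^2$ and $\sigma^2\le\frac{27}4\eps^2$. Take $\tau=400\,\eps^2$. Then $\tau<\frac14<\frac12(1-\sqrt3\,\sigma)$, and
\[
\sqrt{(1-\tau)^2+\sigma^2}+\theta\tau\le1-\tfrac1{16}\tau+\sigma^2\le1-18\,\eps^2 .
\]
So \eqref{eq: hyp} holds, and Theorem~\ref{thm: vanishing} provides a connection with poles on a divisor $D$ of degree at most $400\,\eps^2$. Since $3\,\sigma(E,1)+\deg D<1$, Theorem~\ref{thm: affine} applies. This proves~(1).

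If $\eps$ is small enough, Proposition~\ref{prop: weights} shows that the $c_i$ are positive and within $C\eps$ of~$1$. Let the $w_i$ be coprime positive integers proportional to them. Since $\xi$ has no zeros on~$Y$, the origin is not in~$U$. Dividing the isomorphism $Y^\circ\simeq U/G$ by $\bbC^*$ gives the required description of $M\setminus D$, and $D$ may be replaced by its support.

The class group of $\CP^{[w]}/G$ has rank one. Hence so does that of $M\setminus D$, and the units on $M\setminus D$ are constant. The Picard number of $M$, which equals $b_2(M)$, is therefore one more than the number of components of~$D$.
\end{proof}

\subsection{The Miyaoka--Yau gap}
For a Fano manifold, take $h=c_1/N$ and write $\delta(M)$ for $\delta(E,1)$.\footnote{This number is unrelated to the delta invariant of K-stability.} Explicitly,
\[
\delta(M)=N\,\frac{(2Nc_2-n\,c_1^2)\,c_1^{n-2}}{c_1^n}\,.
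\]
If $g$ is K\"ahler--Einstein with $\Ric=g$, then~\eqref{eq: delta} gives $\eps(g)^2=n(n{-}1)\,\delta(M)/N^2$. In that case, the hypotheses of Theorem~\ref{thm: pinching} are conditions on Chern numbers alone.

\begin{theorem}\label{thm: gap}
Let $M$ be a K-semistable Fano manifold of dimension $n\ge2$ with $\delta(M)\le1/48$. Then $M$ is unirational, and if $b_2(M)=1$, then $M\simeq\CP^n$.

Consequently, on a K-semistable Fano manifold with $b_2=1$ other than~$\CP^n$, every K\"ahler metric in the class $2\pi c_1$ satisfies
\[
\fint|B|^2>\frac{n(n{-}1)}{48\,(n{+}1)^2}\,.
\]
\end{theorem}

\begin{proof}
On a K-semistable Fano manifold, the extension of $TM$ by $\cO$ with class $c_1$ is slope semistable with respect to~$c_1$. This is a theorem of Li~\cite{Li}, extending one of Tian~\cite{Ti}. Thus $\sigma=0$ and $\delta\le1/16$ in~\eqref{eq: data}. As $\tau$ increases to~$\frac12$, the left side of~\eqref{eq: hyp} tends to
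\[
\tfrac14\bigl(1+\sqrt{7/8}\bigr)^2=0.9364\ldots<\tfrac{15}{16}\,.
\]
So Theorem~\ref{thm: vanishing} applies for some $\tau<\frac12$, and Theorem~\ref{thm: affine} gives the first statement. The second follows from~\eqref{eq: delta}.
\end{proof}

\subsection{Examples}\label{ssec: examples}

\begin{example}[The size of the threshold]
The quadric of dimension $n\ge3$ has $b_2=1$, $c_1=nH$, and $2\ch_2=(n{-}2)H^2$, where $H$ is the hyperplane class. Hence
\[
\delta(M)=\frac{(n{+}1)(n{+}2)}{n^2}\,,\qquad\eps(g)^2=1-\frac2{n(n{+}1)}
\]
for its K\"ahler--Einstein metric. So the thresholds in Theorems~\ref{thm: pinching} and~\ref{thm: gap} are optimal up to factors independent of~$n$.

Next, take $\CP^{n-1}$ with $\Ric=g$, and multiply it by a compact curve of the opposite holomorphic sectional curvature. The product has $B=0$ \cite[Example~1]{Br} and $\eps=1+2/n$, and it is not unirational. So the Ricci term cannot be dropped from~$\eps$.
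\end{example}

\begin{example}[Blowing up]
In affine coordinates centered at a point of~$\CP^n$, add to the Fubini--Study form the term $a\,t^2\,i\partial\db\bigl(\chi(|z|/t)\log|z/t|^2\bigr)$, where $\chi$ is a cutoff function equal to $1$ near~$0$ and $a>0$ is small and fixed. For small $t$, this is a K\"ahler form on the blow-up. Its curvature is $O(t^{-2})$ on a set of volume $O(t^{2n})$ and is unchanged elsewhere. Thus $\eps^2=O(t^{2n-4})$, which tends to $0$ when $n\ge3$.
\end{example}

\begin{example}[K\"ahler--Einstein modifications]\label{ex: KE}
Let $n=2k-1$ and $p=k-1\ge1$, and let
\[
M_k=\bbP\bigl(\cO\oplus\cO(p,-p)\bigr)\longrightarrow\CP^{p}\times\CP^{p}.
\]
This is a toric Fano manifold with $b_2=3$. The symmetries of its polytope fix only the origin, so it has a K\"ahler--Einstein metric~\cite{KS,WZ}. Contracting the two sections $D_0$ and $D_\infty$ gives the quotient of $\CP^n$ by a cyclic group of order~$p$.

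Let $a$ and $b$ be the hyperplane classes of the base, labeled so that $a+D_0/p=b+D_\infty/p$. Call this class~$H$, and put $F=D_0+D_\infty$. Then $c_1=2kH-F/p$ and $2\ch_2=k(a^2+b^2)+F^2$, so that
\[
c_1^2/N-2\ch_2=2HF+\lambda F^2\qquad\text{with }|\lambda|\le3 .
\]
On $D_0$, one has $H=b$, $F=p(b-a)$, and $c_1=a+(2k{-}1)b$, and symmetrically on~$D_\infty$. The product of the displayed class with $c_1^{n-2}$ is therefore at most $Ck\binom{2p}{p}(2k)^{p}$. On the other hand,
\[
c_1^n=n\binom{2p}p\int_{-1}^1(k^2-p^2x^2)^p\,dx\ \ge\ \binom{2p}p\,k^{2p}.
\]
Hence $\delta(M_k)\le Ck^3(2/k)^{k-1}$, which tends to zero. So the gap of Theorem~\ref{thm: gap} fails without the hypothesis $b_2=1$.

Every prime divisor on $M_k$ other than $D_0$ and $D_\infty$ is moved by the automorphism group. For large $k$, the divisor in Theorem~\ref{thm: pinching} must therefore be~$F$. Its complement has fundamental group of order~$p$, so the group $G$ cannot be trivial.
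\end{example}

\section{Final remarks}

\subsection{The best constant}
The constants $1/40$ and $1/48$ are surely not sharp. It is natural to guess that, among the K-semistable Fano manifolds with $b_2=1$ other than $\CP^n$, the quadric has the smallest~$\delta(M)$. I have not proved this. Example~\ref{ex: KE} shows that a proof would have to use the Picard number.

\subsection{The other models}
The results above concern only the Bochner--K\"ahler models whose Ricci tensor is close to the metric. The proof uses the negativity of $E^*\otimes E^*\otimes E$ in an essential way. It says nothing about metrics that are close in mean square to ball quotients, or to the mixed products in the classification of~\cite{Ka,Br}.

\appendix
\section{A Scalar Vortex Equation}

This appendix solves the equation used in the proof of Theorem~\ref{thm: vanishing}. Equations in which a Dolbeault class is prescribed occur in the work of Bradlow and Garc\'\i a-Prada~\cite{BG} and of Huang, Lucia, and Tarantello~\cite{HLT}. Here the metric on the bundle may be changed only by a scalar factor. The passage from a uniform integrability bound to a Moser--Trudinger inequality follows an idea of Berman~\cite{Be}.

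\subsection{The problem}
Let $\Sigma$ be a compact Riemann surface with a metric whose area form $\Upsilon$ has total mass~$1$. Write $dd^c=\frac i{2\pi}\partial\db$. In this appendix, degrees and slopes are the ordinary ones, and constants may depend on all the data.

\begin{apptheorem}\label{thm: vortex}
Let $W$ be a Hermitian holomorphic bundle on~$\Sigma$, and let $\hat W$ be the extension of $\cO$ by $W$ with class $\alpha\in H^1(W)$. Suppose that $0<t<-\mu_1(\hat W)$. Then there are a smooth function $\phi$ and a $W$-valued $(0,1)$-form $\beta$, representing a nonzero multiple of~$\alpha$ and harmonic for the metric $e^\phi|\cdot|^2$, such that
\[
dd^c\phi=\bigl(e^\phi|\beta|^2-t\bigr)\,\Upsilon .
\]
\end{apptheorem}

Fix a real number $d$ with $t<d<-\mu_1(\hat W)$. By Serre duality, $\alpha$ is a linear function on $V=H^0(\omega_\Sigma\otimes W^*)$. For $s\in V$, the squared norm $|s|^2$ is a $2$-form. For $\phi$ in the Sobolev space $H^1(\Sigma)$, define
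\[
\cM(\phi)=\min_{\alpha(s)=1}\int|s|^2e^{-\phi},\qquad
\cD(\phi)=\int\frac i{2\pi}\,\partial\phi\wedge\db\phi,\qquad
\phi_0=\int\phi\,\Upsilon .
\]
These are finite, because $\phi\mapsto e^{-\phi}$ carries weakly convergent sequences in $H^1$ to convergent sequences in every $L^p$ with $p<\infty$ \cite[Chapter~2]{Au}.

Let $Z$ be an effective divisor of degree at most~$d$. Then $H^0(\hat W(Z))=0$. Hence $H^0(W(Z))=0$, and the image of $\alpha$ in $H^1(W(Z))$ is nonzero. Dually, the spaces $V(-Z)$ of sections vanishing on~$Z$ form a vector bundle over each symmetric product of degree at most~$d$, and $\alpha$ is nonzero on every fiber. By compactness:
\begin{equation}\label{eq: interp}
\begin{gathered}
\text{there is a bounded subset of $V$ that contains, for each such $Z$,}\\
\text{an element $s\in V(-Z)$ with $\alpha(s)=1$.}
\end{gathered}
\end{equation}

\subsection{A uniform bound}

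\begin{applemma}\label{lem: uniform}
There is a constant $C$ such that $\cM(\psi)\le Ce^{-\psi_0}$ for every $\psi\in H^1$ with $dd^c\psi\ge-d\,\Upsilon$.
\end{applemma}

\begin{proof}
Otherwise, there are such functions $\psi_j$, of mean zero, with $\cM(\psi_j)\to\infty$. The positive measures $\nu_j=dd^c\psi_j+d\,\Upsilon$ have mass~$d$, and one may assume that they converge weakly to a measure~$\nu$.

Given $x\in\Sigma$, let $e$ be the integer part of $\nu(\{x\})$. Choose a coordinate $z$ centered at $x$, defined for $|z|\le2$, such that the closed unit disc has $\nu$-measure less than $e+1$. For some $\eta>0$ and all large~$j$, its $\nu_j$-measure is then at most $e+1-\eta$. By Green's formula, $\psi_j-U_j$ is uniformly bounded on $|z|\le\frac12$, where
\[
U_j(z)=\int_{|\zeta|\le1}\log|z-\zeta|^2\,d\nu_j(\zeta),\qquad z\in\bbC .
\]

Let $\chi$ be a cutoff function equal to $1$ near $z=3$ and supported in $|z-3|<1$, where $U_j\ge0$. By H\"ormander's estimate \cite[\S4.2]{Ho} with the weight $U_j+\eta\log(1+|z|^2)$, there is a solution of $\db v_j=\db\chi/(z-3)$ on~$\bbC$ with
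\[
\int_\bbC|v_j|^2e^{-U_j}(1+|z|^2)^{-\eta}\le C .
\]
Then $P_j=\chi-(z-3)v_j$ is entire, $P_j(3)=1$, and
\[
\int_\bbC|P_j|^2e^{-U_j}(1+|z|^2)^{-1-\eta}\le C .
\]
Since $e^{U_j}\le C(1+|z|^2)^{e+1-\eta}$, the function $P_j$ is a polynomial of degree at most~$e$. Write it as $\prod(z-\zeta)/(3-\zeta)$, and let $P_j^*$ be the product of the factors $z-\zeta$ with $|\zeta|\le1$. Then $|P_j^*|\le8^e|P_j|$ on $|z|\le\frac12$, so
\begin{equation}\label{eq: local}
\int_{|z|\le1/2}|P_j^*|^2e^{-\psi_j}\le C .
\end{equation}

Cover $\Sigma$ by finitely many of the discs $|z|<\frac12$, with distinct centers. Let $Z_j$ be the sum of the zero divisors of the corresponding polynomials~$P_j^*$. Its degree is at most the sum of the masses $\nu(\{x\})$ at the centers, and so at most~$d$. Take $s_j\in V(-Z_j)$ as in~\eqref{eq: interp}. In each chart, $s_j/P_j^*$ is holomorphic on $|z|<2$ and uniformly bounded on $|z|=\frac32$, hence also inside that circle. By~\eqref{eq: local}, the integrals $\int|s_j|^2e^{-\psi_j}$ are bounded. This is a contradiction.
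\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm: vortex}]
Given $\phi\in H^1$, let $\psi$ maximize $\psi_0-\cD(\psi)/2d$ among the functions $\psi\le\phi$ in~$H^1$. A maximizer exists by the direct method, since the constraint bounds $\psi_0$ from above. Varying $\psi$ by nonpositive test functions shows that $dd^c\psi\ge-d\,\Upsilon$. Comparing $\psi$ with $\phi$ shows that $\psi_0\ge\phi_0-\cD(\phi)/2d$. Since $\cM(\phi)\le\cM(\psi)$, Lemma~\ref{lem: uniform} gives
\[
\log\cM(\phi)\le\frac{\cD(\phi)}{2d}-\phi_0+C .
\]

The functional
\[
J(\phi)=\frac{\cD(\phi)}{2t}-\phi_0-\log\cM(\phi)
\]
is unchanged by adding constants to~$\phi$. As $t<d$, it is coercive on the functions of mean zero. The space $V$ is finite dimensional, so $\cM$ is weakly continuous. Hence $J$ has a minimizer~$\phi$. If $s$ is the section that realizes $\cM(\phi)$, the Euler--Lagrange equation is
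\[
dd^c\phi=t\,\Bigl(\frac{|s|^2e^{-\phi}}{\cM(\phi)}-\Upsilon\Bigr).
\]
The right side lies in every $L^p$ with $p<\infty$, so $\phi$ is smooth by elliptic regularity.

Finally, use the metric of $W$ to regard $e^{-\phi}\bar s$ as a $W$-valued $(0,1)$-form. It is harmonic for $e^\phi|\cdot|^2$, since $s$ is holomorphic. By minimality, $s$ is orthogonal to $\ker\alpha$ for the norm $\int|s|^2e^{-\phi}$, so this form represents a nonzero multiple of~$\alpha$. A suitable constant multiple of it is the required~$\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{At} M. F. Atiyah, \textit{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc. \textbf{85} (1957), 181--207.

\bibitem{AB} M. F. Atiyah and R. Bott, \textit{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983), 523--615.

\bibitem{Au} T. Aubin, \emph{Some Nonlinear Problems in Riemannian Geometry}, Springer, 1998.

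\bibitem{Be} R. Berman, \textit{A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics}, Adv. Math. \textbf{248} (2013), 1254--1297.

\bibitem{Bo} S. Bochner, \textit{Curvature and Betti numbers, II}, Ann. of Math. \textbf{50} (1949), 77--93.

\bibitem{BG} S. Bradlow and O. Garc\'\i a-Prada, \textit{Higher cohomology triples and holomorphic extensions}, Comm. Anal. Geom. \textbf{3} (1995), 421--463.

\bibitem{BK} L. Branca and K. Kr\"oncke, \textit{Some isolation and stability results for Einstein manifolds}, arXiv:2506.13248.

\bibitem{Br} R. L. Bryant, \textit{Bochner-K\"ahler metrics}, J. Amer. Math. Soc. \textbf{14} (2001), 623--715.

\bibitem{CGY} S.-Y. A. Chang, M. Gursky, and P. Yang, \textit{A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES \textbf{98} (2003), 105--143.

\bibitem{CO} B.-Y. Chen and K. Ogiue, \textit{Some characterizations of complex space forms in terms of Chern classes}, Quart. J. Math. \textbf{26} (1975), 459--464.

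\bibitem{CDLR} T. Chong, Y. Dong, H. Lin, and Y. Ren, \textit{Rigidity theorems of complete K\"ahler--Einstein manifolds and complex space forms}, arXiv:1409.3703.

\bibitem{DGP} S. Druel, H. Guenancia, and M. P\u aun, \textit{A decomposition theorem for $\mathbb Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

\bibitem{GKP} D. Greb, S. Kebekus, and T. Peternell, \textit{Projective flatness over klt spaces and uniformisation of varieties with nef anti-canonical divisor}, J. Algebraic Geom. \textbf{31} (2022), 467--496.

\bibitem{HI} T. Hisamoto and M. Iwai, \textit{The Miyaoka--Yau inequality and the delta invariant for Fano varieties I}, arXiv:2607.25181.

\bibitem{Ho} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{HLT} Z. Huang, M. Lucia, and G. Tarantello, \textit{Donaldson functional in Teichm\"uller theory}, arXiv:2012.02214.

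\bibitem{Hu} G. Huisken, \textit{Ricci deformation of the metric on a Riemannian manifold}, J. Differential Geom. \textbf{21} (1985), 47--62.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{IK} M. Itoh and D. Kobayashi, \textit{Isolation theorems of the Bochner curvature type tensors}, Tokyo J. Math. \textbf{27} (2004), 227--237.

\bibitem{Iw} M. Iwai, \textit{A Kamishima--Bryant uniformization theorem for klt varieties with Bochner-flat K\"ahler metrics}, arXiv:2612.45758.

\bibitem{Ka} Y. Kamishima, \textit{Uniformization of K\"ahler manifolds with vanishing Bochner tensor}, Acta Math. \textbf{172} (1994), 299--308.

\bibitem{Ko} S. Kobayashi, \emph{Differential Geometry of Complex Vector Bundles}, Princeton University Press, 1987.

\bibitem{KO} S. Kobayashi and T. Ochiai, \textit{Holomorphic projective structures on compact complex surfaces}, Math. Ann. \textbf{249} (1980), 75--94.

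\bibitem{KS} N. Koiso and Y. Sakane, \textit{Non-homogeneous K\"ahler--Einstein metrics on compact complex manifolds}, Lecture Notes in Math. \textbf{1201}, Springer, 1986, 165--179.

\bibitem{La1} R. Lazarsfeld, \textit{Lectures on linear series}, arXiv:alg-geom/9408011.

\bibitem{La2} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{Li} C. Li, \textit{On the stability of extensions of tangent sheaves on K\"ahler--Einstein Fano/Calabi--Yau pairs}, arXiv:1803.01734.

\bibitem{LMZ} C. Li, M. Miao, and K. Zhang, \textit{The sharp volume gap for K\"ahler manifolds with positive Ricci curvature}, arXiv:2608.08193.

\bibitem{Re} I. Reider, \textit{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem{Su} H. M. Sun, \textit{Tilt-stability, vanishing theorems and Bogomolov--Gieseker type inequalities}, arXiv:1609.03245.

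\bibitem{Ti} G. Tian, \textit{On stability of the tangent bundles of Fano varieties}, Internat. J. Math. \textbf{3} (1992), 401--413.

\bibitem{WZ} X.-J. Wang and X. Zhu, \textit{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. \textbf{188} (2004), 87--103.

\end{thebibliography}

\end{document}
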